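\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{lem}[The]{Lemma}
\newtheorem{prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cpl}{\mathsf{c}}

\title{\normalsize\textbf{THE CRITICAL ONE-ARM PROBABILITY FOR THE METRIC\\ GAUSSIAN FREE FIELD ON ARBITRARY GRAPHS}}
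\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study critical level-set percolation for the Gaussian free field on the metric graph of an arbitrary transient weighted graph. We determine, up to absolute multiplicative constants, the probability that the cluster of a vertex leaves a given finite set. The answer is the normalized standard deviation of an average of the field. This average is taken over the endpoint of a killed random walk, whose killing rate is the unique solution of a deterministic equation. Nothing is assumed about the volume growth, the Green's function, the degrees or the weights. When return probabilities and exit times are homogeneous, the answer is given by the square root of a truncated triangle diagram. This single formula contains the one-arm estimates below, at and above the upper critical dimension.
\end{abstract}

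\section{Introduction}
\label{sec:intro}

For the excursion sets of the Gaussian free field on a metric graph, the probability that two points are connected at criticality is an explicit function of the Green's function. This formula of Lupu \cite{Lup} holds on every transient graph. The probability that a point is connected to a set, and in particular the one-arm probability, is a more delicate quantity. It depends on how clusters branch, and it changes behavior at dimension six. The purpose of this article is to show that it too obeys a formula valid on every graph, if one allows for absolute constants.

Let $\mathcal G=(G,\lambda)$ be a connected, locally finite and transient weighted graph. We write $\lambda_x=\sum_y\lambda_{x,y}$ and $\Delta f(x)=\sum_y\lambda_{x,y}(f(y)-f(x))$. Let $X$ be the random walk on $\mathcal G$ with unit jump rate, $p_t(x,y)=P_x(X_t=y)/\lambda_y$ its heat kernel, and $g=\int_0^\infty p_t\dd t$. Under $\P$, let $\phi$ be the centered Gaussian field with covariance $g$. Given $\phi$, each edge $\{x,y\}$ is declared open independently with probability $1-\exp\{-2\lambda_{x,y}(\phi_x)_+(\phi_y)_+\}$. The open clusters are the traces on $G$ of the positive clusters of the field on the metric graph. For $x\in B\subset G$, we write $x\leftrightarrow B^{\cpl}$ if an open path joins $x$ to $G\setminus B$.

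The one-arm probability $\P(x\leftrightarrow B(x,R)^{\cpl})$, where $B(x,R)$ is a ball for a metric $d$ on $G$, has mostly been studied under the conditions
\begin{equation}
\label{eq:power}
\lambda_{x,y}\ge c\lambda_x\ \text{ for }x\sim y,\qquad \lambda(B(x,R))\asymp R^\alpha\ \text{ for }R\ge1,\qquad g(x,y)\asymp(1\vee d(x,y))^{-\nu},
\end{equation}
with $0<\nu\le\alpha-2$. The lower bound $cR^{-\nu/2}$ is proved in \cite{DW,DPRexp}. Drewitz, Pr\'evost and Rodriguez \cite[Theorem~1.1]{DPRarm} showed that it is sharp up to logarithmic factors when $1\le\nu\le\frac\alpha2$, and they removed these factors for $\nu<\frac\alpha2$ in \cite{DPRlow}. On $\mathbb Z^\alpha$, Cai and Ding \cite{CDhigh,CDlow} found the order of the one-arm probability for all $\alpha\neq6$, and Gao \cite{Gao} found the order $R^{-2}(\log R)^{1/2}$ for $\alpha=6$. Under \eqref{eq:power}, Rodriguez, Shi and Zhang \cite{RSZ} obtained the order $R^{-(\alpha-\nu)}$ when $3\nu>2\alpha$. For $3\nu=2\alpha$ they proved bounds which differ by a factor $\log R$, and announced the sharp result. They also give one-sided inequalities on graphs of bounded geometry. Finally, on $\mathbb Z^\alpha$ with $\alpha\ne6$, the probability of connecting a general set to a distant point is compared to a Riesz capacity in \cite{CGLZ}. In all these works, the matching bounds rely on a prescribed power-law geometry.

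To state our main result, fix a finite non-empty set $B\subset G$ and a function $\kappa:B\to[0,\infty)$. Consider the walk which, at $x\in B$, stops with probability $\kappa_x/(\lambda_x+\kappa_x)$ and jumps to $y$ with probability $\lambda_{x,y}/(\lambda_x+\kappa_x)$, and which also stops as soon as it is outside $B$. Let $\pi^\kappa_x$ be the law of its final position when it starts from $x\in G$. We define
\begin{equation}
\label{eq:defv}
v_\kappa(x)=\Big(\sum_{y,z}\pi_x^\kappa(y)\,g(y,z)\,\pi_x^\kappa(z)\Big)^{1/2},
\end{equation}
the standard deviation of the average of $\phi$ under $\pi^\kappa_x$.

\begin{The}
\label{T:main}
For every transient weighted graph $\mathcal G$ as above and every finite non-empty $B\subset G$, there is a unique $\kappa:B\to[0,\infty)$ such that
\begin{equation}
\label{eq:main-eq}
2\Delta v_\kappa=\kappa\,v_\kappa\quad\text{on }B.
\end{equation}
For this $\kappa$ and all $x\in B$,
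\begin{equation}
\label{eq:main}
c\,\frac{v_\kappa(x)}{\sqrt{g(x,x)}}\le\P(x\leftrightarrow B^{\cpl})\le C\,\frac{v_\kappa(x)}{\sqrt{g(x,x)}},
\end{equation}
where $c,C\in(0,\infty)$ are absolute constants.
\end{The}

Thus Theorem~\ref{T:main} removes the logarithmic factors from \cite[Theorem~1.1]{DPRarm}, together with all its hypotheses, and it applies to any set $B$ in place of a ball. If $B$ has a single outer boundary vertex, then $\kappa=0$ and \eqref{eq:main} is Lupu's formula up to constants. The proof takes place on finite graphs with killing, where it treats arbitrary target sets. Heuristically, $\kappa$ is the rate at which a random walk is absorbed by the clusters attached to $B^{\cpl}$.

In general \eqref{eq:main-eq} has no closed-form solution. We obtain $\kappa$ from a finite-dimensional concave maximization problem, see Lemma~\ref{L:exist}. If the graph looks alike from all its vertices, a constant killing rate can be used instead, and the result becomes explicit. Let $T_B$ be the exit time of $X$ from $B$, let $d$ be a metric on $G$ with finite balls, and set $t_R=\sup_xE_x[T_{B(x,R)}]$.

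\begin{The}
\label{T:hom}
Suppose that for some $K<\infty$, all $x,y\in G$, $t\ge0$ and $R\ge1$,
\begin{equation}
\label{eq:hom}
p_t(x,x)\le Kp_t(y,y),\qquad t_R\le KE_x[T_{B(x,R)}],\qquad t_{2R}\le Kt_R.
\end{equation}
Suppose also that $t_1\le K$, and that neighbors are at distance at most $K$. Then, with constants depending only on $K$, for all $x\in G$ and $R\geq1$,
\begin{equation}
\label{eq:triangle}
\P\big(x\leftrightarrow B(x,R)^{\cpl}\big)\asymp\Big(\frac1{g(x,x)}\int_0^\infty\Big(1\wedge\frac t{t_R}\Big)^2p_t(x,x)\dd t\Big)^{1/2}.
\end{equation}
\end{The}

No growth rate is prescribed here, and no Harnack inequality is needed. On a vertex-transitive graph with its graph distance, the first two conditions in \eqref{eq:hom} are automatic. For instance, if such a graph is nonamenable, then $t_R\asymp R$ and \eqref{eq:triangle} is of order $R^{-1}$. As an illustration we record the case \eqref{eq:power}, which contains the one-arm estimates recalled above.

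\begin{Cor}
\label{C:power}
Under \eqref{eq:power}, for all $x\in G$ and $R\ge2$,
\[
\P\big(x\leftrightarrow B(x,R)^{\cpl}\big)\asymp
\begin{cases}
R^{-\nu/2}&\text{if }3\nu<2\alpha,\\
R^{-\nu/2}(\log R)^{1/2}&\text{if }3\nu=2\alpha,\\
R^{-(\alpha-\nu)}&\text{if }3\nu>2\alpha.
\end{cases}
\]
\end{Cor}

We now discuss the proofs. Exploring a cluster reveals part of the variance of $\phi_y$. The exploration martingale of \cite{LW,DW} gives a weak-type bound on this part (Lemma~\ref{L:weak}), which is a pointwise relative of the tail estimate for the cluster capacity in \cite{DPRexp}. The heart of the article is Section~\ref{sec:sets}. There we show that for any random set satisfying this bound, both its capacity and the weighted mass of the loops that hit it are controlled by a triangle diagram. The argument decomposes the diagram into time scales by means of resolvents and uses orthogonality between the scales. This replaces all geometric input, and it produces the square root in \eqref{eq:triangle}.

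For the upper bound we compare the field with a killed field through relative entropy. This method is due to Dewan and Muirhead \cite{DM}, and it was adapted to perturbations of the mass in \cite{RSZ,Gao}. The new point is that for the killing \eqref{eq:main-eq} the entropy can be bounded with no loss, on any graph. The lower bound follows from a minimum principle for a weighted connection probability. This weighted probability, and its representation through the negative clusters, go back to \cite{CDlow}. The identity \eqref{eq:switch} below is in the spirit of the switching identity of \cite{Wer}, but is more elementary.

The article is organized as follows. Section~\ref{sec:pre} sets up the framework and solves a relaxed version of \eqref{eq:main-eq}. Section~\ref{sec:sets} contains the two estimates on random sets. In Section~\ref{sec:arm} we deduce Theorem~\ref{T:main} from an upper and a lower bound, and prove the former. The latter is proved in Section~\ref{sec:lower}. Theorem~\ref{T:hom} and Corollary~\ref{C:power} are the subject of Section~\ref{sec:hom}. In Sections~\ref{sec:pre}--\ref{sec:lower}, the constants $c,C$ are absolute unless stated otherwise, and may change from line to line.

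\section{Preliminaries}
\label{sec:pre}

A \emph{network} is a finite set $V$ with an irreducible, symmetric, positive definite matrix $L$ such that $\lambda_{x,y}:=-L_{x,y}\ge0$ for $x\ne y$. The matrix $g=L^{-1}$ has positive entries, and $\phi$ denotes the centered Gaussian field with covariance $g$. The metric graph $\widetilde V$ has a cable, parametrized by $a\in[0,1]$, for each pair with $\lambda_{x,y}>0$. On this cable $\phi$ equals $(1-a)\phi_x+a\phi_y$ plus $\lambda_{x,y}^{-1/2}$ times an independent standard Brownian bridge. A \emph{cluster} is a connected component of $\{\phi\ne0\}$. Given $|\phi|$, the signs of the clusters are independent and uniform \cite{Lup}. Deterministic functions on $V$ are extended linearly to the cables.

Two operations leave the clusters unchanged. The first is \emph{subdivision}: the point with parameter $a$ on a cable is made a vertex, joined to the two ends with weights $\lambda_{x,y}/a$ and $\lambda_{x,y}/(1-a)$. The function $L1$ is unchanged at the old vertices and vanishes at the new one. The second is \emph{conjugation} by a function $v>0$: after reparametrizing the cables, $\phi/v$ is the field of the network with entries $v(x)L_{x,y}v(y)$. If $L1\ge0$, a network is just a weighted graph with killing measure $L1$. Any network is brought to this form by conjugating with $L^{-1}1$.

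Let $D\subset\widetilde V$ be compact with finitely many components. We subdivide so that its boundary points are vertices, and in sums we identify $D$ with its set of vertices. We write $g^D$ for the Green's function killed on $D$, and $r^D=g-g^D$.

For a non-empty $A\subset V$, let $\K=\K_A$ be the closure of the union of the clusters meeting $A$, and set
\[
\psi_A(y)=\E\big[|\phi_y|;\,y\in\K\big],\qquad y\in\widetilde V.
\]
The \emph{exploration from $A$} is the family $(D_t)_{t\ge0}$, where $D_t$ is the closure of the set of points joined to $A$ by a path of length at most $t$ in $\{\phi\neq0\}$. It increases continuously from $A$ to $\K$. Let $\cF_t$ be generated by $D_t$ and the field on $D_t$, and let $\xi_t$ be the harmonic extension of the field on $D_t$. The strong Markov property states that for any stopping time $T$, given $\cF_T$, the field $\phi-\xi_T$ is centered Gaussian with covariance $g^{D_T}$. Consequently $\xi_t(y)$ is a continuous martingale with bracket $r^{D_t}(y,y)-r^A(y,y)$ and terminal value $\phi_y1_{y\in\K}$, and
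\begin{equation}
\label{eq:cov}
\E[\xi_T(y)\xi_T(y')]=\E[r^{D_T}(y,y')].
\end{equation}
We refer to \cite{LW} and \cite[Section~2]{DW} for these standard facts.

\begin{lem}
\label{L:weak}
For all $y\in\widetilde V$ and $b>0$,
\begin{gather}
\label{eq:weak}
\E[r^\K(y,y)\wedge b]\le4\sqrt b\,\psi_A(y),\qquad r^A(y,y)\le2\psi_A(y)^2,\\
\label{eq:psiP}
\tfrac14\psi_A(y)\le\sqrt{g(y,y)}\,\P(y\in\K)\le4\psi_A(y).
\end{gather}
Moreover $\psi_{\{x\}}(y)=\sqrt{2/\pi}\,g(x,y)g(x,x)^{-1/2}$.
\end{lem}

\begin{proof}
Let $M_t=\xi_t(y)$ and $\psi=\psi_A(y)=\E|M_\infty|$. The variable $M_0$ is Gaussian with variance $r^A(y,y)$, and $\E|M_0|\le\psi$. Hence $r^A(y,y)\le\frac\pi2\psi^2$. If $T$ is the first time at which $|M_t|\ge\sqrt b$, then $\P(T<\infty)\le\psi/\sqrt b$ and $\E\langle M\rangle_T=\E[M_T^2-M_0^2]\le\sqrt b\,\psi$. Therefore $\E[r^\K(y,y)\wedge b]\le(b\,r^A(y,y))^{1/2}+2\sqrt b\,\psi$, which proves \eqref{eq:weak}. Taking $b=g(y,y)$ and using \eqref{eq:cov} gives
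\begin{equation}
\label{eq:second}
\E[\phi_y^2;\,y\in\K]=\E[r^\K(y,y)]\le4\sqrt{g(y,y)}\,\psi.
\end{equation}
The lower bound in \eqref{eq:psiP} follows by Cauchy--Schwarz. The upper bound holds because $r^\K(y,y)=g(y,y)$ when $y\in\K$. Finally, $\psi_{\{x\}}(y)=\E[\phi_y\operatorname{sgn}\phi_x]$ by the independence of the signs.
\end{proof}

Let $\K^+$ and $\K^-$ be defined like $\K$, using only positive or only negative clusters. Let $\cF^-$ be generated by $\K^-$ and the field on $A\cup\K^-$. As in \cite{CDlow}, we consider
\begin{equation}
\label{eq:chi}
\chi(y)=\E[\phi_y1_{y\in\K^+}\,|\,\cF^-],\qquad\text{so that }\E[\chi(y)]=\tfrac12\psi_A(y).
\end{equation}
The function $\chi$ is non-negative and vanishes on $\K^-$. Outside $\K^-$ it equals $\E[\phi_y|\cF^-]$, because the clusters which avoid $A$ have symmetric signs. So $\chi$ is harmonic outside $A\cup\K^-$, and hence subharmonic outside $A$. Taking expectations,
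\begin{equation}
\label{eq:subh}
L\psi_A\le0\quad\text{on }V\setminus A.
\end{equation}

We now add a killing $\kappa:V\to[0,\infty)$, also viewed as a diagonal matrix. It is extended by zero under subdivision, and replaced by $v^2\kappa$ under conjugation. For $s\ge0$, let
\[
g_s=(L+(1+s)\kappa)^{-1},
\]
and define $g_s^D$ and $r_s^D$ accordingly. Note that $g_0$ is killed by $\kappa$ while $g$ is not. \emph{Products of kernels are always taken with respect to $\kappa$}: for kernels $k,k'$ and a function $f$,
\[
kk'(x,y)=\sum_zk(x,z)\kappa_zk'(z,y),\qquad kf(x)=\sum_zk(x,z)\kappa_zf(z),\qquad\Tr k=\sum_z\kappa_zk(z,z).
\]
Expressions involving $L$ are ordinary matrix products. Inequalities between kernels are entrywise unless we say otherwise. The kernels $g$ and $g_s$ commute, and the resolvent identities read
\begin{equation}
\label{eq:res}
g=g_0+g_0g,\qquad g_0=g_s+sg_sg_0,\qquad\partial_sg_s=-g_s^2.
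\end{equation}
As operators on $\ell^2(\kappa)$, one has $0\le r_0^D\le g_0<1$. We set
\begin{equation}
\label{eq:defq}
n=g_0\phi,\qquad q=g_0gg_0,\qquad\sigma(x)=\sigma_\kappa(x)=q(x,x)^{1/2},\qquad\theta_s(x)=g_s^3(x,x).
\end{equation}
We regard $n(x)$ as a vector in the Hilbert space $L^2(\P)$, so that $\langle n(x),n(y)\rangle=q(x,y)$ and $\|n(x)\|=\sigma(x)$. Conjugation by $v$ replaces $\sigma$ by $\sigma/v$. By \eqref{eq:res},
\begin{equation}
\label{eq:split}
g=g_0+g_0^2+q,\qquad\text{and}\qquad g_0^{j+1}(x,x)\le g_0^j(x,x)\ \text{ for }j\ge1,
\end{equation}
where the inequality holds because $\kappa\le L+\kappa$ as quadratic forms.

We write $\phi^\kappa$, $\P^\kappa$ and $\psi^\kappa_A$ for the objects attached to the network $L+\kappa$. By \cite[Proposition~2.1]{Lup}, $\phi^2/2$ is the occupation field of a loop soup whose clusters are those of $\phi$. The field $\phi^\kappa$ is obtained in the same way from a thinning of this soup. Together with the restriction property of the soup, this gives a coupling with the following properties. First, $|\phi^\kappa|\le|\phi|$, so that $\psi_A^\kappa\le\psi_A$. Second, given $\K=\K_A(\phi)$, the field $|\phi^\kappa|$ outside $\K$ is the modulus of a free field with covariance $g_0^\K$. Let $\cC$ be the closure of the cluster of $x$ for $\phi^\kappa$. Since $g_0(x,y)=\E[|\phi^\kappa_x\phi^\kappa_y|;\,y\in\cC]$, and similarly for $g_0^\K$ given $\K$, we get
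\begin{equation}
\label{eq:switch}
\E[r_0^\K(x,y)]=\E\big[|\phi^\kappa_x\phi^\kappa_y|;\ y\in\cC,\ x\in\K\big].
\end{equation}

We end this section by solving a version of \eqref{eq:main-eq} in which the killing on the target set is finite.

\begin{lem}
\label{L:exist}
For every non-empty $A\subset V$ and $\rho\in[\frac12,1)$, there is $\kappa:V\to[0,\infty)$ such that $v=\sigma_\kappa$ is positive and satisfies
\begin{equation}
\label{eq:relaxed}
(L+\tfrac\kappa2)v\ge0\ \text{ on }V,\qquad(L+\tfrac\kappa2)v=0\ \text{ on }V\setminus A,\qquad v(y)\ge\rho\sqrt{g(y,y)}\ \text{ on }A.
\end{equation}
\end{lem}

\begin{proof}
Let $f(t)=\int_0^tu^2(1+u)^{-2}\dd u$, and let $I(\kappa)$ be the ordinary trace of $f(L^{-1/2}\kappa L^{-1/2})$. Since $f$ is convex, so is $I$. With $M=L^{-1/2}\kappa L^{-1/2}$ one has $q=L^{-1/2}f'(M)L^{-1/2}$, and therefore $\partial I/\partial\kappa_x=\sigma_\kappa(x)^2$. Consider the concave function
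\[
J(\kappa)=\min\Big\{2\,v\cdot Lv+\sum_x\kappa_xv(x)^2:\ v(y)\ge\rho\sqrt{g(y,y)}\text{ for all }y\in A\Big\}-I(\kappa).
\]
The minimizer $v$ is unique and satisfies \eqref{eq:relaxed}; in particular it is positive. By its uniqueness, $J$ is differentiable and $\partial J/\partial\kappa_x=v(x)^2-\sigma_\kappa(x)^2$. Use the test function $\rho\sqrt{g(y,y)}1_A(y)$, together with the bound $f(t)\ge\frac{1+\rho^2}2t-C(\rho)$. This shows that $J(\kappa)+\frac{1-\rho^2}2\sum_x\kappa_xg(x,x)$ is bounded above. Hence $J$ has a maximizer $\kappa$, at which $v\le\sigma_\kappa$, with equality where $\kappa>0$.

On the set $\{\kappa=0\}$ we have $Lv\ge0$ and $Ln=\kappa(\phi-n)=0$. The latter implies $L\sigma_\kappa\le0$ there, by the triangle inequality. The maximum principle now gives $\sigma_\kappa\le v$.
\end{proof}

\section{Capacity and loop estimates for random sets}
\label{sec:sets}

In this section we assume that $(L+\kappa)1\ge0$. Then $sg_s1\le1$ for all $s>0$. We consider a random compact set $D\subset\widetilde V$ with finitely many components, and drop the superscript from $r_s^D$. Our only probabilistic assumption is that, for some function $u$,
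\begin{equation}
\label{eq:hyp}
\E[r_0(y,y)\wedge b]\le u(y)\sqrt b\quad\text{for all }y\in V,\ b>0.
\end{equation}
By Lemma~\ref{L:weak}, any subset of the closure $\cC$ of the cluster of $x$ under $\P^\kappa$ satisfies \eqref{eq:hyp} with
\begin{equation}
\label{eq:u}
u(y)=4m\,g_0(x,y),\qquad\text{where }m=g_0(x,x)^{-1/2}.
\end{equation}

We recall some potential theory. Let $\Lambda_s$ be the inverse of the matrix $(g_s(z,z'))_{z,z'\in D}$. It is a Schur complement of $L+(1+s)\kappa$, so its off-diagonal entries are non-positive. Let $h_s(y,z)=\sum_{z'\in D}g_s(y,z')\Lambda_s(z',z)$ be the hitting distribution of $D$ for the killed walk, which is non-increasing in $s$. Then
\begin{equation}
\label{eq:Lambda}
r_s(y,y')=\sum_{z\in D}h_s(y,z)g_s(z,y'),\qquad\Lambda_s'(z,z'):=\partial_s\Lambda_s(z,z')=\sum_y\kappa_yh_s(y,z)h_s(y,z').
\end{equation}
The equilibrium measure of $D$ is $e_D(z)=\sum_{z'}\Lambda_0(z,z')\ge0$, and its total mass is $\capa(D)$. The capacity is bounded by the deterministic constant $1\cdot(L+\kappa)1$. For a symmetric kernel $k$, we set
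\begin{equation}
\label{eq:energy}
\begin{split}
\cE_D(k)&=\sum_{z,z'\in D}\Lambda_0(z,z')k(z,z')\\
&=\sum_ze_D(z)k(z,z)+\sum_{z\ne z'}|\Lambda_0(z,z')|\Big(\frac{k(z,z)+k(z',z')}2-k(z,z')\Big).
\end{split}
\end{equation}
For a function $f$, we write $\cE_D(f)=\cE_D(f\otimes f)$. This is the minimum of $f'\cdot(L+\kappa)f'$ over all $f'$ which agree with $f$ on $D$. Note that $\cE_D(g_0(y,\cdot))=r_0(y,y)$ and $\cE_D(q)=\Tr(gr_0)$.

The time scale $1/s$ will be isolated by the positive semi-definite kernel $w_s=s^3g_s^4$. Since $sg_sg_0\le g_0$, we have
\begin{equation}
\label{eq:w}
w_s\le g_0,\qquad sg_sw_s\le g_0,\qquad w_s1\le1/s,\qquad-\partial_s\theta_s(y)=3s^{-3}w_s(y,y).
\end{equation}
All integrals over $s$ are over $(0,\infty)$. Boundary terms at infinity vanish because $g_s^j=O(s^{-j})$ for $j\ge2$.

Both estimates below use the same truncation. Suppose that $\gamma_s(y)$ and $\zeta_s(y)$ are non-negative random variables, that $\beta_s(y)>0$ is deterministic, and that
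\begin{equation}
\label{eq:gamma}
\gamma_s(y)\le r_0(y,y)\quad\text{and}\quad\gamma_s(y)\le\beta_s(y)\zeta_s(y)\qquad\text{whenever }\kappa_y>0.
\end{equation}
Write $\gamma\le\gamma\wedge b+\gamma^2/b$ with $b=(M\beta_s(y)/s)^2$, and apply \eqref{eq:hyp}. This gives, for any $M>0$,
\begin{equation}
\label{eq:trunc}
\E\int\sum_y\kappa_y\gamma_s(y)\frac{\mathrm{d}s}{s^2}\le M\sum_y\kappa_yu(y)\int\beta_s(y)\frac{\mathrm{d}s}{s^3}+\frac1{M^2}\,\E\int\sum_y\kappa_y\zeta_s(y)^2\dd s.
\end{equation}

\begin{lem}
\label{L:cap}
Under \eqref{eq:hyp}, for all $M>0$,
\[
\E\Big[\sum_z\theta_0(z)e_D(z)\Big]\le C\Big(M\sum_y\kappa_yu(y)\theta_0(y)+M^{-2}\,\E[\capa(D)]\Big).
\]
\end{lem}

\begin{proof}
Taylor's formula gives
\[
\theta_0(z)=105\int s^4g_s^8(z,z)\dd s=105\int\sum_y\kappa_yw_s(y,z)^2\frac{\mathrm{d}s}{s^2}.
\]
Call $(y,z)$ good at scale $s$ if $w_s(z,z)\le70^2w_s(y,y)$. By Cauchy--Schwarz, $w_s(y,z)\le70w_s(y,y)$ for good pairs, and $w_s(y,z)\le w_s(z,z)/70$ for the others. By \eqref{eq:w}, the pairs that are not good contribute at most $\frac{105}{70}\int s^{-3}w_s(z,z)\dd s=\frac12\theta_0(z)$. Hence
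\[
\sum_z\theta_0(z)e_D(z)\le210\int\sum_y\kappa_y\gamma_s(y)\frac{\mathrm{d}s}{s^2},\qquad\gamma_s(y)=\sum_{z:\,(y,z)\text{ good}}w_s(y,z)^2e_D(z).
\]
By \eqref{eq:w} and \eqref{eq:energy}, $\gamma_s(y)\le\cE_D(g_0(y,\cdot))=r_0(y,y)$. So \eqref{eq:gamma} holds with $\beta_s(y)=70w_s(y,y)$ and $\zeta_s(y)=\sum_zw_s(y,z)e_D(z)$. We have $\int s^{-3}\beta_s(y)\dd s=\frac{70}3\theta_0(y)$. Taylor's formula also gives $7\int s^6g_s^8\dd s\le g_0$, whence
\[
\int\sum_y\kappa_y\zeta_s(y)^2\dd s\le\frac17\sum_{z,z'}e_D(z)g_0(z,z')e_D(z')=\frac17\capa(D).
\]
We conclude by \eqref{eq:trunc}.
\end{proof}

The second estimate concerns $\Tr(g_0r_0)$. Up to constants, this is the mass of the loops of the killed walk which hit $D$, weighted by the square of their duration. We need a regularity condition, stated in terms of the kernel
\begin{equation}
\label{eq:qs}
q_s=q-(sg_s)^4q=\sum_{j=0}^3(sg_s)^jg_sg_0g.
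\end{equation}
The kernel $q-q_s$ is positive semi-definite and has non-negative entries. By \eqref{eq:res},
\begin{equation}
\label{eq:qsbounds}
g_s^3\le q_s\le q\qquad\text{and}\qquad q_s\le\frac4s\,g_0g.
\end{equation}
For $W\subset V$ and $K\geq1$, the condition reads
\begin{equation}
\label{eq:reg}
(sg_s\theta_s)(x)\le Kq_s(x,x)\quad\text{for all }s>0\text{ and }x\in W.
\end{equation}
It is automatic for the solution of \eqref{eq:relaxed}, after conjugation, for the following reason.

\begin{lem}
\label{L:reg}
If $\sigma=1$ on $V$, then \eqref{eq:reg} holds with $W=V$ and $K=1$.
\end{lem}

\begin{proof}
Let $\Pi=sg_s$, which is substochastic. We have $q-\Pi^2q\ge g_sg_0g\ge g_s^3$, so that $\theta_s\le1-\|\Pi n\|^2$ on $V$. By Jensen's inequality, $\Pi\theta_s(x)\le1-\|\Pi^2n(x)\|^2=q_s(x,x)$.
\end{proof}

\begin{lem}
\label{L:loop}
Assume \eqref{eq:hyp}, \eqref{eq:reg}, and $\sigma\le1$ on $V$. Assume also that $D$ is connected, contains a vertex, and lies in the union of $W$ and of the cables with both ends in $W$. Then for all $M>0$,
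\[
\E[\Tr(g_0r_0)]\le C\Big(M\sum_y\kappa_yu(y)+K^{3/2}M^{-2}\,\E[\Tr(gr_0)]\Big).
\]
\end{lem}

\begin{proof}
Let $F_j(s)=\Tr(g_s^jr_s)$. Since $-\partial_sr_s=g_sr_s+r_sg_s^D\le g_sr_s+r_sg_s$, we have $-F_j'\le(j+2)F_{j+1}$. Integrating three times gives $F_1(0)\le30\int s^2F_4(s)\dd s$. Write $y'\preceq y$ if $w_s(y',y')\theta_s(y')^{-3/2}\le w_s(y,y)\theta_s(y)^{-3/2}$. By the symmetry of $w_s$ and $r_s$,
\[
\Tr(g_0r_0)\le60\int\sum_y\kappa_y\gamma_s(y)\frac{\mathrm{d}s}{s^2},\qquad\gamma_s(y)=\sum_{y'\preceq y}\kappa_{y'}w_s(y,y')\,s\,r_s(y,y').
\]
By \eqref{eq:Lambda} and \eqref{eq:w}, $\gamma_s(y)\le\sum_zh_0(y,z)g_0(z,y)=r_0(y,y)$. If $y'\preceq y$, Cauchy--Schwarz gives $w_s(y,y')\le w_s(y,y)\theta_s(y)^{-3/4}\theta_s(y')^{3/4}$. So \eqref{eq:gamma} holds with
\[
\beta_s(y)=w_s(y,y)\theta_s(y)^{-3/4},\qquad\zeta_s(y)=\sum_{z\in D}h_s(y,z)\vartheta_s(z),\qquad\text{where }\vartheta_s=sg_s(\theta_s^{3/4}).
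\]
By \eqref{eq:w}, $\int s^{-3}\beta_s(y)\dd s=\frac43\theta_0(y)^{1/4}\le\frac43$. In view of \eqref{eq:trunc} and \eqref{eq:Lambda}, it remains to prove the deterministic inequality
\begin{equation}
\label{eq:bessel}
\int\sum_{z,z'\in D}\Lambda_s'(z,z')\vartheta_s(z)\vartheta_s(z')\dd s\le CK^{3/2}S,\qquad\text{where }S=\Tr(gr_0)=\cE_D(q).
\end{equation}

Let $\omega(z,z')=\frac12\|n(z)-n(z')\|^2\in[0,1]$. By \eqref{eq:energy},
\begin{equation}
\label{eq:omega}
\sum_{z\ne z'}|\Lambda_0(z,z')|\,\omega(z,z')\le S.
\end{equation}
Since $q-q_s$ is positive semi-definite,
\begin{equation}
\label{eq:psd}
\tfrac12\big(q_s(z,z)+q_s(z',z')\big)\le\omega(z,z')+q_s(z,z').
\end{equation}
Apart from original vertices, $D$ contains the vertices created by subdivision, which we call tips. If $z$ is a tip, it has a parameter $a\in(0,1)$ on some cable from $x$ to $y$, and we may assume that the segment $[x,z]$ lies in $D$. We then set $\delta(z)=2a(1-a)\omega(x,y)$. At the original vertices we set $\delta=0$. The function $sg_s\theta_s$ is linear on cables, and $q_s$ is bilinear. Thus Jensen's inequality, \eqref{eq:reg}, and \eqref{eq:psd} applied to $(x,y)$ give
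\[
\vartheta_s(z)^{4/3}\le(sg_s\theta_s)(z)\le K\big(q_s(z,z)+\delta(z)\big)\quad\text{for all }z\in D.
\]
Using \eqref{eq:psd} again, and $\omega,\delta\le1$, we find
\[
\vartheta_s(z)\vartheta_s(z')\le CK^{3/2}\big(\omega(z,z')+\delta(z)+\delta(z')+q_s(z,z')^{3/2}\big).
\]
We bound the contributions of these terms to \eqref{eq:bessel} in turn.

For $z\ne z'$ we have $\Lambda_s(z,z')\le0$, so $\int\Lambda_s'(z,z')\dd s\le|\Lambda_0(z,z')|$. By \eqref{eq:omega}, the term $\omega$ contributes at most $S$.

For a tip $z$ as above, $\sum_{z'}\Lambda_s(z,z')$ is the rate at which the killed walk escapes from $D$ at $z$. It lies between $0$ and $\lambda_{x,y}/(1-a)$ for all $s$. Moreover $\omega(x,z)=a^2\omega(x,y)$ and $|\Lambda_0(x,z)|\ge\lambda_{x,y}/a$. Hence
\[
\delta(z)\int\sum_{z'}\Lambda_s'(z,z')\dd s\le2a\lambda_{x,y}\,\omega(x,y)\le2|\Lambda_0(x,z)|\,\omega(x,z).
\]
By \eqref{eq:omega}, the terms $\delta$ contribute at most $CS$.

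Finally, \eqref{eq:qsbounds} and $q\le1$ give $\int q_s(z,z')^{3/2}\dd s\le12\,g_0g(z,z')$. Since $\Lambda_s'\le\Lambda_0'$ and $g_0g=g_0^2+q$, the last term contributes at most
\[
12\sum_{z,z'}\Lambda_0'(z,z')(g_0^2+q)(z,z')=12\big(\Tr(r_0^2)+\Tr(r_0gr_0)\big)\le24S.
\]
Here we used $r_0\le g$ for the first trace, and the operator inequality $r_0^2\le r_0$ for the second. This proves \eqref{eq:bessel}.
\end{proof}

\section{Critical one-arm probability}
\label{sec:arm}

Theorem~\ref{T:main} rests on the next two propositions. In both, $A$ is a non-empty subset of a network and $\kappa$ is a killing. The first is stated in a generality which will be useful in Section~\ref{sec:hom}.

\begin{prop}
\label{P:upper}
Let $v>0$ satisfy $(L+\frac\kappa2)v\ge0$ and $\sigma\le v$ on $V$. Suppose that after conjugation by $v$, \eqref{eq:reg} holds on a set $W$ which contains $V\setminus A$ and its neighbors. Then, with $C$ depending only on $K$,
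\[
\psi_A\le C(\psi_A^\kappa+v)\quad\text{on }V\setminus A.
\]
\end{prop}

\begin{prop}
\label{P:lower}
If $v=\sigma_\kappa$ is positive and satisfies \eqref{eq:relaxed}, then $\psi_A\ge cv$ on $V$.
\end{prop}

We postpone their proofs and first derive the theorem.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $A$ be the outer vertex boundary of $B$, let $V=B\cup A$, and let $L$ be the inverse of the restriction of $g$ to $V\times V$. This network is the trace of $\mathcal G$ on $V$. It satisfies $Lf=-\Delta f$ on $B$, and its edges differ from those of $\mathcal G$ only between points of $A$. By symmetry, $\P(x\leftrightarrow B^{\cpl})=\frac12\P(x\in\K_A)$ for $x\in B$. By \eqref{eq:psiP}, the bounds \eqref{eq:main} amount to $\psi_A\asymp v_\kappa$.

For $\rho\in[\frac12,1)$, let $\kappa^\rho$ and $v^\rho$ be given by Lemma~\ref{L:exist}. We have $\psi_A^{\kappa^\rho}\le2v^\rho$ on $A$. By \eqref{eq:subh} for the network $L+\kappa^\rho$ and the maximum principle, the same holds on $V$. Lemma~\ref{L:reg} and Propositions~\ref{P:upper} and \ref{P:lower} therefore give
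\begin{equation}
\label{eq:rho}
cv^\rho\le\psi_A\le Cv^\rho\quad\text{on }B.
\end{equation}
Now let $\rho\uparrow1$. For $y\in A$, \eqref{eq:split} gives $(L_{y,y}+\kappa^\rho_y)^{-1}\le g_0(y,y)\le(1-\rho^2)g(y,y)$, so that $\kappa^\rho_y\to\infty$. On $B$, the function $\kappa^\rho=2\Delta v^\rho/v^\rho$ remains bounded, by \eqref{eq:rho} and because $v^\rho(y)^2\le g(y,y)$. Along a subsequence it converges on $B$ to some $\kappa$. Then $g_0(x,y)\kappa^\rho_y\to\pi_x^\kappa(y)$, and thus $v^\rho\to v_\kappa$ on $V$. The limit solves \eqref{eq:main-eq}, and \eqref{eq:rho} yields \eqref{eq:main}.

Uniqueness follows by an argument of Brezis--Oswald type \cite{BO}. Let $\kappa$ and $\kappa'$ be two solutions, and put $v=v_\kappa$, $v'=v_{\kappa'}$ and $\varrho=v/v'$. Note that $\varrho=1$ on $A$. Extend both $\kappa$ and $\kappa'$ by the same constant on $A$, use the convexity of $I$ from the proof of Lemma~\ref{L:exist}, and let the constant tend to infinity. This gives the inequality in
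\[
0\le\sum_{x\in B}(\kappa_x-\kappa'_x)\big(v(x)^2-v'(x)^2\big)=-2\sum_{\{x,y\}}\lambda_{x,y}v'(x)v'(y)(\varrho_x-\varrho_y)^2\Big(1+\frac1{\varrho_x\varrho_y}\Big).
\]
The equality follows from \eqref{eq:main-eq} by summation by parts, and the last sum runs over the edges meeting $B$. Hence $\varrho=1$ on $V$, and $\kappa=\kappa'$ by \eqref{eq:main-eq}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:upper}]
By conjugation we may assume that $v=1$. Then $\sigma\le1$ and $g_01\le2$. Fix $x\notin A$. If $g(x,x)\le4$, then $\psi_A(x)\le2$ and we are done. Otherwise, \eqref{eq:split} gives $g(x,x)\le2g_0(x,x)+1$, so that
\begin{equation}
\label{eq:m}
g_0(x,x)\ge g(x,x)/4\qquad\text{and}\qquad m=g_0(x,x)^{-1/2}\le1.
\end{equation}

Consider the exploration from $\{x\}$. In this proof, $\xi_t$ denotes the extension of the explored values which is harmonic for $L+\kappa$. It has the sign of $\phi_x$ everywhere. Let $Z_t=\sum_y\kappa_y\xi_t(y)$. Under $\P^\kappa$, $|Z_t|$ is a continuous martingale with $\E^\kappa|Z_0|\le2m$ and $\E^\kappa Z_0^2\le4m^2$. Let $T$ be the first time at which $|Z_t|\ge1$ or $D_t$ meets $A$, and let $D=D_T$. Then $\{x\in\K_A\}\subset\{T<\infty\}$, and
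\begin{equation}
\label{eq:T}
\P^\kappa(T<\infty)\le\P^\kappa(x\in\K_A)+2m.
\end{equation}

We claim that the relative entropy $\mathsf H$ of $\P^\kappa$ with respect to $\P$ on $\cF_T$ satisfies
\begin{equation}
\label{eq:entropy}
\mathsf H\le\tfrac12\E^\kappa[\Tr(gr_0)].
\end{equation}
In the next lines, determinants, norms and scalar products refer to $\ell^2(\kappa)$. We have $\mathrm d\P^\kappa/\mathrm d\P=\det(1+g)^{1/2}e^{-\|\phi\|^2/2}$. Under $\P$ and given $\cF_T$, the field has covariance $g^D$ and mean $(1+g^D)\xi_T$. A Gaussian integration shows that the density on $\cF_T$ is
\[
\Big(\frac{\det(1+g)}{\det(1+g^D)}\Big)^{1/2}\exp\Big\{-\frac12\langle\xi_T,(1+g^D)\xi_T\rangle\Big\}.
\]
The scalar product is at least $\|\xi_T\|^2$, and $\E^\kappa\|\xi_T\|^2=\E^\kappa[\Tr r_0]$ by \eqref{eq:cov}. Since $1+g=(1-g_0)^{-1}$, and likewise with killing on $D$,
\[
\log\frac{\det(1+g)}{\det(1+g^D)}=\sum_{j\ge1}\frac1j\Tr\big(g_0^j-(g_0^D)^j\big)\le\sum_{j\ge1}\Tr(g_0^{j-1}r_0)=\Tr r_0+\Tr(gr_0).
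\]
This proves \eqref{eq:entropy}.

By \eqref{eq:split} and the operator inequality $g_0^2\le g_0$, we have $\Tr(gr_0)\le2\Tr(g_0r_0)+\Tr(qr_0)$. By \eqref{eq:cov}, $q\le1$ and the definition of $T$,
\[
\E^\kappa[\Tr(qr_0)]\le\E^\kappa[Z_T^2]\le\E^\kappa[Z_0^2]+\E^\kappa|Z_T|\le6m.
\]
Lemma~\ref{L:loop} applies to $D$ with $u$ as in \eqref{eq:u}, for which $\sum_y\kappa_yu(y)\le8m$. It gives
\[
\E^\kappa[\Tr(gr_0)]\le CMm+CK^{3/2}M^{-2}\,\E^\kappa[\Tr(gr_0)]+6m.
\]
The left-hand side is finite, since $r_0\le g_0$. Choosing $M$ large in terms of $K$, we get $\mathsf H\le Cm$.

The relative entropy dominates the squared Hellinger distance. Hence $(\sqrt{\P(F)}-\sqrt{\P^\kappa(F)})^2\le\mathsf H$ for all $F\in\cF_T$. With $F=\{T<\infty\}$ and \eqref{eq:T}, we obtain $\P(x\in\K_A)\le2\P^\kappa(x\in\K_A)+Cm$. We conclude by \eqref{eq:psiP} and \eqref{eq:m}.
\end{proof}

\section{The lower bound}
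\label{sec:lower}

This section is devoted to Proposition~\ref{P:lower}. By conjugation we assume that $v=1$, and we write $\psi=\psi_A$. Since $n$ is linear on cables and $q\ge0$, we have $\frac12\le\sigma^2\le1$ on $\widetilde V$. We use $\sigma$ only through these bounds, so we may subdivide freely.

In this section $X$ denotes the diffusion on $\widetilde V$ associated with $L+\frac\kappa2$, and $H_D$ its hitting time of $D$. By \eqref{eq:relaxed}, $X$ is not killed before $H_A$. Let $\ell_t$ be the sum over $y\in V$ of $\kappa_y$ times the local time of $X$ at $y$. By the Feynman--Kac formula, $L$ and $L+\kappa$ correspond to weighting the paths of $X$ by $e^{\ell_t/2}$ and $e^{-\ell_t/2}$ respectively. For a stopping time $\tau\le H_A$, we set
\[
\pp_\tau=\P\big(\K\cap X_{[0,\tau]}\ne\emptyset\big),
\]
which is a function of the path. Note that $\pp_\tau=1$ if $\tau=H_A$.

\begin{lem}
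\label{L:fkg}
If $\tau\le H_A$ and $\ell_\tau$ is bounded, then $\psi(x)\ge E_x[e^{\ell_\tau/2}\psi(X_\tau)(1-\pp_\tau)]$ for all $x\in\widetilde V$.
\end{lem}

\begin{proof}
The function $\chi$ from \eqref{eq:chi} is $L$-harmonic outside $A\cup\K^-$ and vanishes on $\K^-$. Hence
\[
\chi(x)=E_x\big[e^{\ell_\tau/2}\chi(X_\tau);\,\K^-\cap X_{[0,\tau]}=\emptyset\big].
\]
For a fixed point $y$ and a fixed compact set $\Gamma$, both $\phi_y1_{y\in\K^+}$ and the event $\{\K^-\cap\Gamma=\emptyset\}$ are increasing in $\phi$. The latter is $\cF^-$-measurable. The FKG inequality for positively correlated Gaussian fields \cite{Pitt} gives $\E[\chi(y);\,\K^-\cap\Gamma=\emptyset]\ge\frac12\psi(y)\P(\K\cap\Gamma=\emptyset)$. The claim follows by Fubini's theorem.
\end{proof}

We will show that $\pp_\tau$ is small when $\psi(x)$ is small, for a time $\tau$ at which $\ell_\tau$ is of order one with positive probability. There are two cases, according to whether short or long loops are responsible for $\sigma^2\ge\frac12$. To distinguish them, let $N=g_0n$. By \eqref{eq:split},
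\[
q(y,y')=g_0^3(y,y')+g_0^4(y,y')+\langle N(y),N(y')\rangle.
\]
Therefore
\begin{equation}
\label{eq:N}
\|N\|\le1,\qquad0\le\langle N(y),N(y')\rangle\le g(y,y'),\qquad\theta_0\ge\tfrac18\ \text{ on }\{\|N\|\le\tfrac12\}.
\end{equation}
Moreover $(L+\kappa)N=\kappa n$. Let $\cN=\{y\in\widetilde V:\|N(y)\|\ge\frac18\}$.

\begin{lem}
\label{L:short}
Let $\tau_1=H_\cN\wedge H_A\wedge\inf\{t:\ell_t\ge1\}$. Then $E_x[\pp_{\tau_1}]\le C\psi(x)^{1/2}$ for all $x\in\widetilde V$.
\end{lem}

\begin{lem}
\label{L:long}
For every $z\in\cN$ there is a stopping time $\tau_2\le H_A$ with $\ell_{\tau_2}\le\frac1{48}$ such that
\[
P_z\big(\ell_{\tau_2}=\tfrac1{48}\text{ or }\tau_2=H_A\big)\ge\tfrac1{32}\qquad\text{and}\qquad E_z[\pp_{\tau_2}]\le C\psi(z)^{1/2}.
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{P:lower}]
The function $\psi$ is continuous and positive on $\widetilde V$. Let $\delta$ be its minimum, attained at $x$. We may assume that $\delta\le1$. Start $X$ from $x$ and run it until $\tau_1$. If $X_{\tau_1}\in\cN$, run it further for the time $\tau_2$ given by Lemma~\ref{L:long} with $z=X_{\tau_1}$. Call $\tau$ the total time. Then $\ell_\tau\le2$, and with probability at least $\frac1{32}$ we have $\ell_\tau\ge\frac1{48}$ or $\pp_\tau=1$.

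By Lemmas~\ref{L:fkg} and \ref{L:short},
\[
E_x[\psi(X_{\tau_1})\wedge1]\le E_x[\psi(X_{\tau_1})(1-\pp_{\tau_1})]+E_x[\pp_{\tau_1}]\le C\delta^{1/2}.
\]
A union bound, Lemma~\ref{L:long} and Jensen's inequality then give $E_x[\pp_\tau]\le C\delta^{1/4}$. On the other hand, Lemma~\ref{L:fkg} and the minimality of $\psi(x)$ imply
\[
1\ge E_x[e^{\ell_\tau/2}(1-\pp_\tau)]\ge1+\tfrac1{96}\big(\tfrac1{32}-E_x[\pp_\tau]\big)-e\,E_x[\pp_\tau].
\]
Hence $E_x[\pp_\tau]\ge c$, and so $\delta\ge c$.
\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{L:short}]
If $x\in\cN$, then $\pp_{\tau_1}=\P(x\in\K)$, and the claim follows from \eqref{eq:psiP} because $g(x,x)\ge\frac12$. Let now $x\notin\cN$. Subdivide so that $x$ is a vertex and $\|N(y)-N(y')\|\le\frac18$ for all neighbors $y,y'$. Define $f=(3-8\|N\|)_+\wedge1$ on the vertices, and extend it linearly. Then $f=1$ on $\{\|N\|\le\frac18\}$ and $f=0$ on $\{\|N\|\ge\frac12\}$. For any two points of a cable, $|f(y)-f(y')|\le8\|N(y)-N(y')\|$.

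Let $\mu=(L+\kappa)f$, so that $f=\sum_yg_0(\cdot,y)\mu_y$. Up to time $\tau_1$ we have $f(X_t)=1$ and $\ell_t\le1$. Thus, for fixed $\K$,
\[
P_x(H_\K\le\tau_1)\le e^{1/2}E_x\big[e^{-\ell_{H_\K}/2}f(X_{H_\K})\big]=e^{1/2}\sum_yr_0^\K(x,y)\mu_y.
\]
We take expectations, and use \eqref{eq:switch} and Cauchy--Schwarz. This gives
\begin{equation}
\label{eq:CS}
E_x[\pp_{\tau_1}]^2\le e\,\E\big[(\phi_x^\kappa)^2;\,x\in\K\big]\ \E\Big[\Big(\sum_{y\in\cC}\phi^\kappa_y\mu_y\Big)^2\Big]=e\,\E[r_0^\K(x,x)]\ \E[\cE_\cC(f)],
\end{equation}
where the equality follows from \eqref{eq:switch} and \eqref{eq:cov}. Let $m=g_0(x,x)^{-1/2}$. Since $r_0^\K(x,x)\le r^\K(x,x)\wedge m^{-2}$, \eqref{eq:weak} shows that $\E[r_0^\K(x,x)]\le4\psi(x)/m$. It therefore suffices to prove that $\E[\cE_\cC(f)]\le Cm$.

Let $D=\cC\cap\{\|N\|\le\frac12\}$. We apply Lemma~\ref{L:cap} with \eqref{eq:u}, using $g_01\le2$, $\theta_0\le1$ and \eqref{eq:N}. With $M$ a large constant, we get $\E[\capa(D)]\le Cm$. We finish by showing that
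\begin{equation}
\label{eq:cutoff}
\cE_\cC(f)\le C\capa(D).
\end{equation}
Subdivide at the boundary points of $\cC$ and $D$. For a scalar or vector-valued function $F$, write
\[
\cE(F)=F\cdot(L+\kappa)F=\sum_{\{y,y'\}}\lambda_{y,y'}\|F_y-F_{y'}\|^2+\sum_y\big((L+\kappa)1\big)_y\|F_y\|^2.
\]
Let $\eta$ be the equilibrium potential of $D$, so that $\eta=1$ on $D$ and $\cE(\eta)=\capa(D)$. Since $\eta f=f$ on $\cC$, we have $\cE_\cC(f)\le\cE(\eta f)$. For neighbors $y,y'$,
\[
|\eta_yf_y-\eta_{y'}f_{y'}|\le9|\eta_y-\eta_{y'}|+8\|\eta_yN_y-\eta_{y'}N_{y'}\|,
\]
whence $\cE(\eta f)\le C\cE(\eta)+C\cE(\eta N)$. Expanding the square and using $(L+\kappa)N=\kappa n$, we find
\[
\cE(\eta N)=\sum_{\{y,y'\}}\lambda_{y,y'}\langle N_y,N_{y'}\rangle(\eta_y-\eta_{y'})^2+\sum_y\kappa_y\eta_y^2\langle N_y,n_y\rangle\le2\cE(\eta).
\]
The last step uses $\sum_y\kappa_y\eta_y^2\le\cE(\eta)$, which holds because $L$ is positive definite. This proves \eqref{eq:cutoff}.
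\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:long}]
Let $F(y)=\langle N(y),N(z)\rangle/\|N(z)\|$, which lies in $[0,1]$. Let $\tau_2$ be the first time at which $F(X_t)\le\frac1{16}$, or $\ell_t=\frac1{48}$, or $X_t\in A$. We have $F(z)\ge\frac18$ and $|(L+\frac\kappa2)F|\le\frac32\kappa$. By optional stopping,
\[
\tfrac18\le E_z[F(X_{\tau_2})]+\tfrac32E_z[\ell_{\tau_2}]\le\tfrac1{16}+P_z\big(\ell_{\tau_2}=\tfrac1{48}\text{ or }\tau_2=H_A\big)+\tfrac1{32},
\]
which is the first claim. For fixed $\K$, let $h(y)=E_z[e^{\ell_{H_\K}/2};\,X_{H_\K}=y]$ be the hitting distribution of $\K$ for $L$. By \eqref{eq:N},
\[
r^\K(z,z)=\sum_{y,y'}h(y)g(y,y')h(y')\ge\Big\|\sum_yh(y)N(y)\Big\|^2\ge\Big(\sum_yh(y)F(y)\Big)^2\ge\frac{P_z(H_\K\le\tau_2)^2}{256}.
\]
Thus $E_z[\pp_{\tau_2}]^2\le\E[(256\,r^\K(z,z))\wedge1]\le64\psi(z)$, by \eqref{eq:weak}.
\end{proof}

\section{Homogeneous graphs}
\label{sec:hom}

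We return to the infinite graph $\mathcal G$ and the walk $X$ of Section~\ref{sec:intro}. Constants may now depend on $K$. For $T>0$, let
\[
\Phi(T)=\sup_x\Big(\int_0^\infty\Big(1\wedge\frac tT\Big)^2p_t(x,x)\dd t\Big)^{1/2},\quad\text{so that }\Phi(T)\le\Phi(T/M)\le M\Phi(T)\text{ for }M\ge1.
\]
By \eqref{eq:hom}, every $x$ attains this supremum up to a constant. For finite $B$, we define $\psi_{B^{\cpl}}$ as before, on the metric graph of $\mathcal G$. By \eqref{eq:psiP}, Theorem~\ref{T:hom} asserts that $\psi_{B(x,R)^{\cpl}}(x)\asymp\Phi(t_R)$.

Let $W$ consist of $B$ and its neighbors. We approximate $\mathcal G$ by finite connected sets $V\supset W$ increasing to $G$, with $L$ the restriction of $-\Delta$ to $V$ and $A=V\setminus B$. The law of the field on $W$ converges, so $\psi_A\to\psi_{B^{\cpl}}$ on $W$. We take $\kappa_x=\lambda_x/T$. If $p^V$ is the heat kernel killed outside $V$, then
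\begin{equation}
\label{eq:heat}
\begin{split}
\theta_s(x)&=\int_0^\infty\frac{t^2}{2T^2}e^{-(1+s)t/T}p^V_t(x,x)\dd t,\\
\sigma(x)^2&=\int_0^\infty\Big(1-\Big(1+\frac tT\Big)e^{-t/T}\Big)p_t^V(x,x)\dd t\le\Phi(T)^2.
\end{split}
\end{equation}
Let $\bar\theta_s$ be the supremum over $x\in G$ of the first integral with $p$ in place of $p^V$. The ratio $p_t^V(x,x)/p_t(x,x)$ tends to $1$ locally uniformly in $t$, and the relative weight of large $t$ in that integral decreases with $s$. Hence, once $V$ is large enough, \eqref{eq:hom} gives
\begin{equation}
\label{eq:thetahom}
\theta_s\le\bar\theta_s\ \text{ on }V\qquad\text{and}\qquad\theta_s\ge\frac{\bar\theta_s}{2K}\ \text{ on }W,\qquad\text{for all }s\ge0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:hom}]
We begin with the upper bound. By \eqref{eq:thetahom} and \eqref{eq:qsbounds}, condition \eqref{eq:reg} holds on $W$ with constant $2K$. So Proposition~\ref{P:upper} applies with the constant function $v=\Phi(T)$. We combine it with \eqref{eq:subh} for $L+\kappa$ and with $\psi^\kappa_A\le\psi_A$, and let $V\uparrow G$. For $x\in B'\subset B$ and all $T>0$, this yields
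\begin{equation}
\label{eq:iter}
\psi_{B^{\cpl}}(x)\le CE_x\big[e^{-T_{B'}/T}\psi_{B^{\cpl}}(X_{T_{B'}})\big]+C\Phi(T).
\end{equation}
We iterate this inequality as in \cite{RSZ,Gao}. For $r\ge1$ and $t>0$, the Markov property gives $E_x[T_{B(x,r)}]\le t+P_x(T_{B(x,r)}>t)\,t_{2r}$. With $t=t_r/(2K)$, it follows from \eqref{eq:hom} that $E_x[\exp\{-T_{B(x,r)}/t_r\}]\le1-c$.

Let $\Psi(R)=\sup_x\psi_{B(x,R)^{\cpl}}(x)$. Fix an integer $k\geq1$, and let $R\ge8kK$ and $r=R/(8k)$. To leave $B'=B(x,R/4)$, the walk must successively leave $k$ balls of radius $r$, each centered at its current position. Moreover, it leaves $B'$ at a point of $B(x,R/2)$. Hence \eqref{eq:iter} with $T=t_r$ gives
\[
\Psi(R)\le C(1-c)^k\Psi(R/2)+C(k)\Phi(t_R).
\]
We have $\Phi(t_{R/2})\le K\Phi(t_R)$, and we choose $k$ so that $CK(1-c)^k\le\frac12$. For $1\le R\le8kK$, we have $\Psi(R)\le\sup_x\sqrt{g(x,x)}\le C\Phi(1)\le C\Phi(t_R)$. Here we used $e^{-t}\le\lambda_xp_t(x,x)\le1$ and $1\le t_R\le C$. By induction, $\Psi(R)\le C\Phi(t_R)$ for all $R\geq1$.

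We turn to the lower bound. Let $x\in B$, with $B$ finite, and take $T=4E_x[T_B]$. We show that $\psi_{B^{\cpl}}(x)\ge c\Phi(T)$, which is enough by \eqref{eq:hom}. Under $\P^\kappa$, explore from $\{x\}$ until $A$ is reached or the cluster is exhausted. Let $D$ be the explored set, $\xi$ the corresponding harmonic extension, and $Z=\sum_y\kappa_y\xi(y)$. By \eqref{eq:thetahom} and interpolation along cables, $\theta_0\ge\bar\theta_0/(4K)$ on $D$. Lemma~\ref{L:cap} with \eqref{eq:u} and $M=C\bar\theta_0^{-1/2}$ gives $\E^\kappa[\capa(D)]\le Cm\bar\theta_0^{-1/2}$.

Let $f=g_01\le1$. The measure $\sum_{z'}\Lambda_0(\cdot,z')f(z')=\sum_y\kappa_yh_0(y,\cdot)$ is non-negative, and its mass is $\sum_ze_D(z)f(z)\le\capa(D)$. Therefore
\[
\E^\kappa[Z^2]=\E^\kappa[\cE_D(f)]\le Cm\bar\theta_0^{-1/2}.
\]
Next, $\E^\kappa[\phi_xZ]=f(x)\ge\frac34$ if $V$ is large, while
\[
\E^\kappa[\phi_xZ;\,x\notin\K_A]=\sum_y\kappa_y\E^\kappa[g_0^{\K_A}(x,y)]\le\frac{E_x[T_B]}T=\frac14.
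\]
By Cauchy--Schwarz and \eqref{eq:second}, it follows that $\frac14\le4m^{-1}\psi^\kappa_A(x)\,\E^\kappa[Z^2]$. Thus $\psi_{B^{\cpl}}(x)^2\ge c\bar\theta_0$, and by \eqref{eq:heat},
\begin{equation}
\label{eq:shorttimes}
\int_0^{2KT}\frac{t^2}{T^2}\,p_t(x,x)\dd t\le C\psi_{B^{\cpl}}(x)^2.
\end{equation}
For large times we use the second bound in \eqref{eq:weak}, which gives $\int_0^\infty(p_t-p_t^B)(x,x)\dd t\le2\psi_{B^{\cpl}}(x)^2$. For $t\ge2KT$, Markov's inequality and \eqref{eq:hom} yield
\[
p_t^B(x,x)\le P_x(T_B>t/2)\sup_yp_{t/2}(y,y)\le\tfrac14p_{t/2}(x,x).
\]
Consequently $\int_{2KT}^\infty p_t(x,x)\dd t\le2\psi_{B^{\cpl}}(x)^2+\frac12\int_{KT}^\infty p_t(x,x)\dd t$. Together with \eqref{eq:shorttimes}, this proves $\Phi(T)\le C\psi_{B^{\cpl}}(x)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:power}]
Let $\beta=\alpha-\nu$. Under \eqref{eq:power}, neighbors are at bounded distance, $p_t(x,x)\asymp(1+t)^{-\alpha/\beta}$ for $t\geq0$, and $E_x[T_{B(x,R)}]\asymp R^\beta$ for $R\ge1$. We refer to \cite[Sections~2 and~3]{DPRgeo} and \cite[Lemma~2.1]{RSZ}. Thus Theorem~\ref{T:hom} applies, and the square of the one-arm probability is of order
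\[
R^{-2\beta}\int_1^{R^\beta}t^{2-\alpha/\beta}\dd t+R^{-\nu}.
\]
The three cases of the corollary correspond to $\alpha/\beta<3$, $\alpha/\beta=3$ and $\alpha/\beta>3$.
\end{proof}

\end{document}
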